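\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[subsection]
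\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{subsection}

\title[Equidistribution in the Rank Aspect]{Plancherel Equidistribution and Low-Lying Zeros for Orthogonal Groups of Growing Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the vertical Sato--Tate law for automorphic forms on definite orthogonal groups $\Or_n/\Q$ when the level is bounded and the rank $n$ tends to infinity. The theorem is uniform in the weight, has error term $n^{-n/3}$, and allows Hecke operators of height up to $n^{\delta n}$. In level one and trivial weight, this height is a fixed power of the analytic conductor. It follows that the power sums of the Satake parameters converge to explicit independent Gaussians. In particular, the spectrum of Kneser's neighbor operator on even unimodular lattices is asymptotically normal. Using the endoscopic classification, we also verify the Katz--Sarnak prediction, for test functions of restricted support, in a family of $L$-functions of conductor one and unbounded degree.

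The main input is that a random lattice in a genus of large rank is very unlikely to have a rational isometry of small height other than $\pm1$. We derive this from Siegel's mass formula, without estimating any orbital integral.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
Fix a prime $p$ and let $\pi$ vary in a large family of automorphic forms. How is the Satake parameter of $\pi$ at $p$ distributed? This is the vertical Sato--Tate problem, and the expected answer is the $p$-adic Plancherel measure. We study it for families that grow only because the group does.

\subsubsection{Fixed Groups}
For $\GL_2$, the problem was solved by Sarnak \cite{Sar87}, Serre \cite{Ser97}, and Conrey--Duke--Farmer \cite{CDF97}. Shin \cite{Shi12} and Shin--Templier \cite{ST16} treated groups with discrete series in the weight and level aspects, and Matz--Templier \cite{MT21} treated Maass forms on $\GL_n$.

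The quantitative results of \cite{ST16, MT21} allow Hecke operators whose size is a small power of the analytic conductor. This is the range needed to test the predictions of Katz--Sarnak \cite{KS99} and Sarnak--Shin--Templier \cite{SST16} on low-lying zeros. In all of these works the group is fixed, and the constants and exponents are allowed to depend on it.

\subsubsection{Growing Rank}
Families of level one and trivial weight are already very large in high rank. For example, the functions on the set of even unimodular lattices of rank $n$ form a space of automorphic forms on $\Or_n$, and the mass formula shows that its dimension is at least $n^{n^2/4+o(n^2)}$. The first Hecke operator on this space is Kneser's $p$-neighbor operator $T_p$. Its spectrum was computed for $n=24$ and $p=2$ by Nebe--Venkov \cite{NV01}, and for $n\le 24$ and all $p$ by Chenevier--Lannes \cite{CL19}. Chenevier \cite{Che22} studied the limit $p\to\infty$ with $n$ fixed.

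The results we know of for $n\to\infty$ concern the identity operator. Bannai \cite{Ban90} showed that unimodular lattices with isometry group $\{\pm1\}$ carry almost all of the mass. Deng and Wang \cite{DW26} recently gave a lower bound for the number of level one self-dual cusp forms on $\GL_n$ with trivial infinitesimal character, by estimating the elliptic terms of the trace formula. In both cases, only elements of finite order have to be controlled. A general Hecke operator also brings in elements of infinite order, with denominators that may be superexponential in $n$.

\subsection{Results}
\subsubsection{Setup}\label{sec setup}
Write $n=2m$ or $n=2m+1$. Let $\cG$ be a genus of positive definite integral lattices of rank $n$. We say that $\cG$ has \emph{exponent dividing $N$} if $NL^\#\subseteq L$ for $L\in\cG$, where $L^\#$ is the dual lattice. Let $H$ be the hyperbolic plane. A prime $p$ is \emph{good} if $L\otimes\Z_p$ is isomorphic to $H^m$, or to $H^m\perp\langle 2u\rangle$ with $u\in\Z_p^\times$.

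The basic examples are the even lattices of determinant $1$ for $n\equiv0\pmod 8$, and of determinant $2$ for $n\equiv\pm1\pmod 8$. We call these genera $\cG_n$. Every prime is good for them, so they give forms of level one.

Let $\xi$ be an irreducible representation of the compact group $\Or(n)$ on which $-1$ acts trivially. Let $\cF=\cF(\cG,\xi)$ be a basis of the automorphic forms of weight $\xi$ on $\cG$, consisting of Hecke eigenforms at all good primes (see \S\ref{sec trace}). At a good prime, $\pi\in\cF$ has a Satake parameter
\[
x_p(\pi)=(x_1,\dotsc,x_m)\in(\C^\times)^m/W,
\]
where $W$ is generated by permutations and inversions of the coordinates. Put $U=\USp(2m)$ for $n$ odd and $U=\SO(2m)$ for $n$ even. The Plancherel measure $\mu_p$ is the distribution of the eigenvalues $x_1^{\pm1},\dotsc,x_m^{\pm1}$ of $u\in U$ under the probability measure proportional to
\begin{equation}\label{eq plancherel}
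\det(1-p^{-1}\Ad u)^{-1}\,du.
\end{equation}

\begin{dfn}
Let $S$ be a finite set of good primes. A \emph{test polynomial} is a Laurent polynomial $\Phi$ in $(x_p)_{p\in S}$ that is $W$-invariant in each $x_p$. It has \emph{height at most $Y$} if its degrees $d_p$ in the $x_p$ satisfy $\prod_p p^{d_p}\le Y$. Here $x_1^{a_1}\cdots x_m^{a_m}$ has degree $\sum|a_i|$. We write $\Phi(\pi)$ for the value of $\Phi$ at the Satake parameters of $\pi$, and $\|\Phi\|$ for the maximum of $|\Phi|$ on the compact torus.
\end{dfn}

\subsubsection{Main Theorem}

\begin{thm}\label{thm main}
There is an absolute constant $\delta>0$ with the following property. Fix $N$, and let $n$ be large in terms of $N$. Then for every genus $\cG$ of rank $n$ and exponent dividing $N$, every $\xi$, and every test polynomial $\Phi$ of height at most $n^{\delta n}$,
\[
\left|\frac1{|\cF|}\sum_{\pi\in\cF}\Phi(\pi)-\int\Phi\prod_{p\in S}d\mu_p\right|\le n^{-n/3}\,\|\Phi\|.
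\]
\end{thm}

The measure $\mu_p$ itself varies with $n$, but it has a limit in the coordinates
\[
P_k(x)=\sum_{i=1}^m(x_i^k+x_i^{-k}).
\]

\begin{thm}\label{thm gaussian}
Consider a sequence of pairs $(\cG,\xi)$ of bounded exponent, with $n\to\infty$ through integers of one parity. Let $S$ be a finite set of primes that are good for all of them, and choose $\pi\in\cF$ uniformly. Then the variables $P_k(x_p(\pi))$, for $p\in S$ and $k\ge1$, converge in moments and in finite-dimensional distributions to independent real Gaussians with
\[
\text{variance }\ \frac{k}{1-p^{-k}},\qquad
\text{mean }\ \begin{cases}0&k\text{ odd},\\ (-1)^n/(1+p^{-k/2})&k\text{ even}.\end{cases}
\]
\end{thm}

Kneser's operator acts by $p^{n/2-1}P_1$. Hence the eigenvalues of $p^{1-n/2}T_p$ on even unimodular lattices are asymptotically normal, with mean $0$ and variance $p/(p-1)$.

\subsubsection{Side Effects}
The range of heights gives a density estimate: at a fixed good prime, the proportion of forms that violate the Ramanujan bound by a factor $p^\theta$ is at most $n^{-\delta\theta n/2}$ (Theorem \ref{thm density}). The proof also gives the size of $\cF$, uniformly in the weight; see \eqref{eq dimension}.

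\subsubsection{Limitations and Potential Extensions}
Our proof gives $\delta=10^{-12}$, and we have not tried to optimize this. Some restriction is necessary. For $\cG_n$ and $\Phi=P_1^2$, the contribution of the constant function alone shows that $\delta$ cannot exceed $1/2$.

We only treat definite orthogonal groups over $\Q$. We expect the argument to adapt to definite unitary groups. Indefinite groups would need a further idea, since we use the Euclidean geometry of the lattices throughout.

\subsection{Application to Low-Lying Zeros}\label{sec zerosintro}
Let $n=2m+1\equiv\pm1\pmod 8$, and take $\cG=\cG_n$ and $\xi$ trivial. Let $\cF_n^\gen\subseteq\cF$ be the set of forms with generic Arthur parameter (see \S\ref{sec zeros}). For these forms, the completed standard $L$-function
\[
\Lambda(s,\pi)=\prod_{i=1}^m\Gamma_\C(s+i-\tfrac12)\cdot L(s,\pi)
\]
is entire. It has degree $2m$, conductor $1$, and root number $(-1)^{m(m+1)/2}=1$. The logarithm of its analytic conductor is asymptotic to $\cL:=n\log n$.

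Let $\widehat\varphi$ be real, even, smooth and compactly supported, and put $\varphi(x)=\int\widehat\varphi(u)e^{2\pi iux}\,du$. Writing the zeros of $\Lambda(s,\pi)$ as $\frac12+i\tau$ with $\tau\in\C$, define
\[
Z(\pi,\varphi)=\sum_\tau\varphi\left(\frac{\tau\cL}{2\pi}\right).
\]

\begin{thm}\label{thm zeros}
We have $|\cF_n^\gen|/|\cF|\to1$. Let $j\ge1$, and suppose that $\widehat\varphi$ is supported in $[-\delta/(8j),\delta/(8j)]$. Then, as $n\to\infty$,
\[
\frac1{|\cF_n^\gen|}\sum_{\pi\in\cF_n^\gen}Z(\pi,\varphi)^j
\]
converges to the $j$th moment of a Gaussian with mean $\widehat\varphi(0)+\frac12\varphi(0)$ and variance $2\int_\R|u|\widehat\varphi(u)^2\,du$.
\end{thm}

These are the limiting moments of the corresponding statistic for the eigenvalues of $\SO(\text{even})$ \cite{HR03}. The case $j=1$ says that the one-level density is $1+\sin(2\pi x)/(2\pi x)$ on these test functions. The allowed support is small, but it does not shrink as the degree grows. We do not assume the Riemann hypothesis, and we make no claim that the $L$-functions in the family are primitive.

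\subsection{Summary of Argument}
\subsubsection{Graph Model}
The argument follows the pattern of the Erd\H os--R\'enyi proof \cite{ER63} that a random graph is asymmetric. A permutation that moves few vertices imposes few conditions on a graph, but there are few such permutations. A permutation that moves many vertices forces quadratically many coincidences between edges, so a crude count of permutations is enough.

For us, a lattice replaces the graph, and inner products of short vectors replace the edges. Siegel's mass formula takes the place of independence. It is used as a first-moment bound, as in the Conway--Thompson theorem \cite[Ch.~II, \S9]{MH73}.

\subsubsection{Full Argument}\mbox{}

\noindent\underline{Step 1:}
The trace of a Hecke operator is an average over $L\in\cG$ of a sum over the rational isometries $\gamma$ of $L\otimes\Q$. The elements $\pm1$ give the Plancherel integral. In \S\ref{sec hecke}, we bound the other terms using the height $D=[L:L\cap\gamma L]$ and the smaller rank $r$ of $\gamma\pm1$. For small $r$, the bound decays roughly like $D^{-n/2}$.

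\noindent\underline{Step 2:}
In \S\ref{sec siegel}, we bound the average number of sublattices of $L$ of small determinant, and the probability that $L$ has two tuples of short vectors with the same Gram matrix.

\noindent\underline{Step 3:}
If $r\le n/100$, the subspace moved by $\pm\gamma$ meets $L$ in a lattice of determinant at most $(2N)^rD$. The average number of such sublattices grows roughly like $D^{n/2}$. This cancels the decay from Step 1 and leaves a saving of $n^{-crn}$ (\S\ref{sec small}).

\noindent\underline{Step 4:}
If $r>n/100$, we find about $n/500$ short vectors $v_i$ such that the $v_i$ and the $\gamma v_i$ are jointly independent. Their two Gram matrices agree, an event of probability at most $n^{-cn^2}$ (\S\ref{sec large}).

\noindent\underline{Step 5:}
We compute the limit of $\mu_p$ in \S\ref{sec limit} and deduce the theorems in \S\ref{sec final}.

\subsection{Conditionality}
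Theorems \ref{thm main}, \ref{thm gaussian} and \ref{thm density} are unconditional. Theorem \ref{thm zeros} uses the endoscopic classification \cite{Art13, Tai19}, and inherits its reliance on the twisted weighted fundamental lemma.

\subsection{Notation}
\begin{itemize}
\item $N$ is fixed, $\cG$ has exponent dividing $N$, and $n$ is large in terms of $N$.
\item $C$ is a constant depending only on $N$. It may change from line to line.
\item $\delta=10^{-12}$ and $Y=n^{\delta n}$.
\item $\det L=\covol(L)^2$, and $\Gram(v)$ is the Gram matrix of a tuple $v$.
\item $\lambda_i(L)$ is the $i$th successive minimum of $L$, as a length.
\item $\mass(\cG)=\sum_L|\Or(L)|^{-1}$, summed over isometry classes.
\item $\PP$ and $\E$ refer to the probability measure on classes proportional to $|\Or(L)|^{-1}$.
\end{itemize}

\section{Hecke Operators and Test Functions}\label{sec hecke}
Fix $L_0\in\cG$. Put $V=L_0\otimes\Q$, $G=\Or(V)$, $K_p=\Or(L_0\otimes\Z_p)$ and $K=\prod_pK_p$. We give each $K_p$ volume one.

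\subsection{The Satake Transform}\label{sec satake}
We recall standard facts from \cite{Mac71, Gro98} and \cite[Chs.~4, 6]{CL19}. Let $p$ be good. The $K_p$-double cosets in $G(\Q_p)$ are represented by elements $p^a$ with $a=(a_1\ge\dots\ge a_m\ge0)$. Here $p^a$ acts on the $i$th hyperbolic plane with eigenvalues $p^{\pm a_i}$. Put $|a|=\sum a_i$.

Restriction to $\SO(V)(\Q_p)$, followed by the Satake transform $f\mapsto\widehat f$, identifies the Hecke algebra of $(G(\Q_p),K_p)$ with the $W$-invariant Laurent polynomials. Real polynomials correspond to real functions. By triangularity, the polynomials of degree at most $d$ correspond to the functions supported on the double cosets with $|a|\le d$.

On the split group $\SO(V)(\Q_p)$, Macdonald's inversion formula reads
\begin{equation}\label{eq inversion}
f(g)=\int\widehat f(x)\,\omega_x(g^{-1})\,d\mu_p(x),
\end{equation}
where $\omega_x$ is the spherical function. For $x$ in the compact torus, $|\omega_x|\le\Xi_p\le1$, where $\Xi_p=\omega_{(1,\dotsc,1)}$. We need a bound on $\Xi_p$ that is uniform in the rank.

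\begin{lem}\label{lem xi}
If $a$ has at most $r$ nonzero entries, then
\[
\Xi_p(p^a)\le(1-p^{-2})^{-nr}\,p^{|a|(r+2-n/2)}.
\]
\end{lem}

\begin{proof}
Let $c_a$ be the indicator function of the double coset of $p^a$ in the special orthogonal group. Let $\chi_a$ be the character of the dual group with highest weight $a$, and put $\rho(a)=\sum a_i(n/2-i)$.

The double coset has volume at least $p^{2\rho(a)}$. By the Lusztig--Kato formula, $p^{\rho(a)}\chi_a-\widehat c_a$ is a nonnegative combination of transforms of double cosets. Both facts are in \cite{Gro98}. Evaluating at $(1,\dotsc,1)$ gives
\[
p^{2\rho(a)}\,\Xi_p(p^a)\le\widehat c_a(1)\le p^{\rho(a)}\chi_a(1).
\]
The representation with highest weight $a$ occurs in $\bigotimes_{i\le r}\Sym^{a_i}\C^{2m}$. The generating series of the symmetric powers shows that
\[
\dim\Sym^k\C^{2m}\le p^{2k}(1-p^{-2})^{-n}.
\]
Hence $\chi_a(1)\le p^{2|a|}(1-p^{-2})^{-nr}$. Finally, $\rho(a)\ge(n/2-r)|a|$.
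\end{proof}

\subsection{Values at Rational Isometries}
For a lattice $L\subset V$ in $\cG$ and $\gamma\in G(\Q)$, define
\begin{align*}
D_L(\gamma)&=[L:L\cap\gamma^{-1}L],\\
r(\gamma)&=\min\{\rank(\gamma-1),\ \rank(\gamma+1)\},\\
w_L(\gamma)&=\min\bigl\{1,\ 2^{nr(\gamma)}D_L(\gamma)^{r(\gamma)+2-n/2}\bigr\}.
\end{align*}
All three are unchanged when $\gamma$ is replaced by $-\gamma$.

A test polynomial $\Phi$ is the Satake transform of a bi-$K$-invariant function $f_\Phi$ on $G(\A^\infty)$ whose component at each $p\notin S$ is the indicator function of $K_p$.

\begin{lem}\label{lem testfunction}
We have $f_\Phi(1)=\int\Phi\prod_p d\mu_p$. Suppose that $\Phi$ has height at most $Y$, and let $L=gL_0$ with $g\in G(\A^\infty)$. Then $f_\Phi(g^{-1}\gamma g)=0$ unless $D_L(\gamma)\le Y$, and
\[
|f_\Phi(g^{-1}\gamma g)|\le\|\Phi\|\,w_L(\gamma).
\]
\end{lem}

\begin{proof}
The first claim is \eqref{eq inversion}. For the others, we may assume that $g^{-1}\gamma g$ lies in $K_p$ for $p\notin S$. Let $a(p)$ index its double coset at $p\in S$. Then
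\[
L/(L\cap\gamma^{-1}L)\cong\bigoplus_{p,i}\Z/p^{a(p)_i}\Z.
\]
So $D_L(\gamma)=\prod p^{|a(p)|}$, which gives the claim on the support.

The same group is isomorphic to $((\gamma\pm1)L+L)/L$ for either sign. It is therefore generated by $r(\gamma)$ elements, and each $a(p)$ has at most $r(\gamma)$ nonzero entries. By \eqref{eq inversion},
\[
|f_\Phi(g^{-1}\gamma g)|\le\|\Phi\|\prod_{p\in S}\Xi_p(p^{a(p)}).
\]
We conclude using $\Xi_p\le1$, Lemma \ref{lem xi}, and $\zeta(2)<2$.
\end{proof}

\subsection{The Trace Formula}\label{sec trace}
The automorphic forms of weight $\xi$ on $\cG$ are the functions $F$ from $G(\A^\infty)/K$ to the space of $\xi$ such that $F(\gamma g)=\xi(\gamma)F(g)$ for $\gamma\in G(\Q)$. The classes in $\cG$ are indexed by $G(\Q)\backslash G(\A^\infty)/K$, so this space is the finite sum $\bigoplus_L\xi^{\Or(L)}$.

Every double coset at a good prime is stable under inversion. Real test polynomials therefore act by commuting self-adjoint operators. In particular, the eigenbasis $\cF$ exists, and $\Phi(\pi)$ is real whenever $\Phi$ has real coefficients.

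Choose representatives $L=g_LL_0$ for the classes. Summing the traces of the diagonal blocks of a Hecke operator gives
\begin{equation}\label{eq trace}
\sum_{\pi\in\cF}\Phi(\pi)=\mass(\cG)\,\E\sum_{\gamma\in G(\Q)}f_\Phi(g_L^{-1}\gamma g_L)\tr\xi(\gamma).
\end{equation}
We do not group this sum into conjugacy classes.

\section{Averages over a Genus}\label{sec siegel}
We use two elementary bounds repeatedly. A lattice of rank $k$ has at most $\nu^k$ sublattices of index $\nu$, as one sees by passing through sublattices of prime index. Its isometry group has order at most $3^{k^2}$, because it injects into $\GL_k(\Z/3\Z)$.

\subsection{A Uniform Bound from Siegel's Formula}
For a positive definite integral $k\times k$ matrix $T$, let $R(L,T)$ be the number of $v\in L^k$ with $\Gram(v)=T$. For $k<n-1$, Siegel's theorem \cite{Sie35} states that
\[
\E\,R(L,T)=\frac{(\det T)^{(n-k-1)/2}}{(\det L)^{k/2}}\prod_{i=0}^{k-1}\frac{\pi^{(n-i)/2}}{\Gamma((n-i)/2)}\prod_p\alpha_p(T).
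\]
Here, with $L_p=L\otimes\Z_p$ of volume one,
\[
\alpha_p(T)=\lim_{e\to\infty}p^{ek(k+1)/2}\vol\{v\in L_p^k:\Gram(v)\equiv T\bmod p^e\}.
\]

\begin{lem}\label{lem siegel}
For $1\le k\le n/100$,
\[
\E\,R(L,T)\le C^{kn}\,n^{-kn/2+k^2/4}\,(\det T)^{(n-k)/2}.
\]
\end{lem}

\begin{proof}
By Stirling's formula, the product over $i$ is at most $C^{kn}n^{-kn/2+k^2/4}$. Since $\det L$ and $\det T$ are at least $1$, it remains to bound the local densities.

Let $\psi$ be a character of $\Q_p$ with kernel $\Z_p$. The characters of the group of symmetric matrices over $\Z_p$ are $T\mapsto\psi(\frac12\tr BT)$. Here $B$ is symmetric over $\Q_p$, and is taken modulo integral symmetric matrices with even diagonal. Fourier inversion gives
\[
\alpha_p(T)\le\sum_B|I_p(B)|,\qquad I_p(B)=\int_{L_p^k}\psi\bigl(\tfrac12\tr(B\Gram(v))\bigr)\,dv.
\]
Let $\nu_p(B)$ be the index of $\{z\in\Z_p^k:Bz\in\Z_p^k\}$ in $\Z_p^k$. Expand $|I_p(B)|^2$ in variables $v$ and $v+y$, and integrate over $v$. This gives
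\[
|I_p(B)|^2\le\vol\Bigl\{y\in L_p^k:\sum_lB_{il}y_l\in L_p^\#\text{ for all }i\Bigr\}\le\nu_p(NB)^{-n}.
\]

Now take the product over $p$. The resulting map $B\mapsto NB\in M_k(\Q/\Z)$ has fibers of size at most $2^kN^{k^2}$. An element of $M_k(\Q/\Z)$ is a homomorphism $\Z^k\to(\Q/\Z)^k$, and at most $\nu^k\cdot\nu^k$ of these have a kernel of index $\nu$. Therefore
\[
\prod_p\alpha_p(T)\le2^kN^{k^2}\sum_{\nu\ge1}\nu^{2k-n/2}\le C^{kn}.\qedhere
\]
\end{proof}

\subsection{Sublattices of Small Determinant}

\begin{prop}\label{prop sublattices}
For $1\le k\le n/100$ and $X\ge1$,
\[
\E\,\#\{A\subseteq L:\rank A=k,\ \det A\le X\}\le C^{kn}\,n^{-kn/2+7k^2}\,X^{n/2+2k}.
\]
\end{prop}

\begin{proof}
Minkowski's second theorem gives $\prod\lambda_i(A)^2\le k^k\det A$. Also, $A$ has a basis with $|b_i|\le k\lambda_i(A)$; see \cite[Chs.~V, VIII]{Cas59}. The Gram matrix $T$ of this basis satisfies $\det T\le X$ and
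\[
\prod_iT_{ii}\le X':=k^{3k}X.
\]
There are at most $(X')^k$ choices for the diagonal of $T$. Each other entry then has at most $3\sqrt{T_{ii}T_{ll}}$ possible values. The number of possible $T$ is thus at most
\[
3^{k^2}(X')^{2k}\le3^{k^2}n^{6k^2}X^{2k}.
\]
Apply Lemma \ref{lem siegel} to each of them.
\end{proof}

\subsection{Coincidences of Gram Matrices}
For the next estimate, counting the entries of $T$ separately loses too much. We count a column at a time.

\begin{lem}\label{lem ellipsoid}
Let $Q$ be a positive definite $k\times k$ matrix with diagonal entries at most $B$, where $B\ge k$. Then at most $(CB/\sqrt k)^k$ vectors $z\in\Z^k$ satisfy $z^TQ^{-1}z\le B$.
\end{lem}

\begin{proof}
The unit cubes centered at these vectors lie within distance $\sqrt k/2$ of the ellipsoid $z^TQ^{-1}z\le B$. Comparing support functions, they lie in the ellipsoid $z^TQ_1^{-1}z\le1$, where $Q_1=2BQ+(k/2)I$. Hadamard's inequality gives $\det Q_1\le(3B^2)^k$, and the unit ball has volume at most $(C/\sqrt k)^k$.
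\end{proof}

From now on, put
\begin{equation}\label{eq parameters}
\eta=10^{-4},\qquad s=\lfloor n/500\rfloor,\qquad t=\lfloor\eta n/50\rfloor.
\end{equation}

\begin{prop}\label{prop coincidence}
With probability at least $1-n^{-10\delta n^2}$, there are no tuples $v,v'\in L^s$ such that:
\begin{itemize}
\item the $2s$ vectors $v_i,v_i'$ are linearly independent,
\item each has squared length at most $4n^{1+\eta}$,
\item $\Gram(v)=\Gram(v')$.
\end{itemize}
\end{prop}

\begin{proof}
Put $B=4n^{1+\eta}$. The Gram matrix of $(v,v')$ is positive definite and has the form
\[
T=\begin{pmatrix}T_1&T_2\\T_2^T&T_1\end{pmatrix}.
\]
Let $Q$ be a leading $k\times k$ block of $T$, and let $z$ consist of the first $k$ entries of a later column. Positivity of $T$ gives $z^TQ^{-1}z\le B$. By Lemma \ref{lem ellipsoid} and the inequality $(s/k)^k\le e^s$, the number of choices for $T_1$ is at most
\[
B^s\prod_{k=1}^{s-1}(CB/\sqrt k)^k\le C^{n^2}(B/\sqrt s)^{s^2/2}.
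\]
Given $T_1$, there are at most $(CB/\sqrt s)^{s^2}$ choices for $T_2$. The number of possible $T$ is therefore at most
\[
C^{n^2}n^{\frac32(\frac12+\eta)s^2}.
\]

Each $T$ has $\det T\le B^{2s}$, so Lemma \ref{lem siegel} with $k=2s$ gives
\[
\E\,R(L,T)\le C^{n^2}n^{-sn+s^2+(1+\eta)(sn-2s^2)}.
\]
In the product of these two bounds, the exponent of $n$ is
\[
\eta sn-\tfrac14s^2-\tfrac12\eta s^2\le-10^{-7}n^2.
\]
The claim follows by Markov's inequality.
\end{proof}

\section{Rational Isometries of Small Height}
This section proves the key estimate:

\subsection{Statement}

\begin{thm}\label{thm key}
We have
\[
\E\sum_{\substack{\gamma\in G(\Q),\ \gamma\ne\pm1\\ D_L(\gamma)\le Y}}w_L(\gamma)\le3n^{-2n/5}.
\]
\end{thm}

It is the sum of Propositions \ref{prop small} and \ref{prop large}. Both use a crude count.

\begin{lem}\label{lem crude}
Let $A$ be a positive definite lattice of rank $k$. At most $3^{k^2}D^{2k+2}$ isometries $\gamma$ of $A\otimes\Q$ satisfy $[A:A\cap\gamma^{-1}A]\le D$.
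\end{lem}

\begin{proof}
Such a $\gamma$ is determined by the isometry $A\cap\gamma^{-1}A\to\gamma A\cap A$ that it induces. These two sublattices have the same covolume, so both have index at most $D$. There are at most $D^{k+1}$ choices for each, and at most $3^{k^2}$ isometries between them.
\end{proof}

\subsection{Isometries Moving Few Dimensions}\label{sec small}

\begin{lem}\label{lem moved}
Suppose that $V'=(\gamma-1)V$ has dimension $r$. Then $A=L\cap V'$ satisfies
\[
\det A\le(2N)^rD_L(\gamma).
\]
\end{lem}

\begin{proof}
Let $\pr$ be the orthogonal projection onto $V'$. Put $P=\pr(L)$ and $M=L\cap\gamma^{-1}L$. Since $A^\#=\pr(L^\#)$, we have $NA^\#\subseteq P\subseteq A^\#$. Hence
\[
\det A=[A^\#:A]\le N^r[P:A].
\]
The orthogonal complement of $V'$ is $\ker(\gamma-1)$. So $\gamma-1$ is invertible on $V'$, and its determinant there has absolute value at most $2^r$. Moreover,
\[
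(\gamma-1)\pr(M)=(\gamma-1)M\subseteq A.
\]
It follows that
\[
\covol(A)\le2^r\covol(\pr(M))\le2^rD_L(\gamma)\covol(P).
\]
In other words, $[P:A]\le2^rD_L(\gamma)$.
\end{proof}

\begin{prop}\label{prop small}
The terms with $1\le r(\gamma)\le n/100$ contribute at most $2n^{-2n/5}$ to the expectation in Theorem \ref{thm key}.
\end{prop}

\begin{proof}
Fix the values $r=r(\gamma)$ and $D=D_L(\gamma)$. At the cost of a factor $2$, assume that $\rank(\gamma-1)=r$. Let $A$ be as in Lemma \ref{lem moved}. By Proposition \ref{prop sublattices}, the average number of possible $A$ is at most
\[
C^{rn}\,n^{-0.43rn}\,D^{n/2+2r}.
\]
The element $\gamma$ is determined by its restriction to $A\otimes\Q$, and $[A:A\cap\gamma^{-1}A]\le D$. By Lemma \ref{lem crude}, each $A$ arises from at most $3^{r^2}D^{2r+2}$ elements. Each of these has $w_L(\gamma)\le2^{nr}D^{r+2-n/2}$.

The pair $(r,D)$ therefore contributes at most $C^{rn}n^{-0.43rn}D^{5r+4}$. The sum over $D\le Y$ is at most
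\[
\bigl(C^n\,n^{-0.43n}\,Y^{10}\bigr)^r\le n^{-2rn/5}.
\]
Now sum over $r\ge1$.
\end{proof}

\subsection{Isometries Moving Many Dimensions}\label{sec large}
We first show that every sublattice of moderate index has short vectors in almost all directions. Recall the parameters \eqref{eq parameters}.

\begin{lem}\label{lem short}
With probability at least $1-n^{-10\delta n^2}$, every sublattice $M\subseteq L$ of index at most $Y$ satisfies $\lambda_{n-t+1}(M)^2\le n^{1+\eta}$.
\end{lem}

\begin{proof}
Suppose that $M$ violates the bound. Banaszczyk's transference theorem \cite{Ban93} states that $\lambda_{n-t+1}(M)\lambda_t(M^\#)\le n$. So $M^\#$ has $t$ independent vectors of squared length at most $n^{1-\eta}$. They generate a lattice $A'$ with $\det A'\le n^{(1-\eta)t}$.

Since $[M^\#:L^\#]\le Y$, the lattice $A=N(A'\cap L^\#)$ is a sublattice of $L$ of rank $t$ with
\[
\det A\le N^{2t}Y^2n^{(1-\eta)t}\le N^{2t}n^{(1-\eta/2)t}.
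\]
Here we used $2\delta n\le\eta t/2$. By Proposition \ref{prop sublattices}, $L$ has such a sublattice with probability at most
\[
C^{tn}n^{-\eta tn/4+9t^2}\le C^{tn}n^{-0.07\eta tn}.
\]
This suffices, because $0.07\,\eta t\ge13\delta n$ for large $n$.
\end{proof}

\begin{lem}\label{lem pairs}
Suppose that $L$ has the property in Lemma \ref{lem short}. Let $\gamma\in G(\Q)$ satisfy $D_L(\gamma)\le Y$ and $r(\gamma)>n/100$. Then $M=L\cap\gamma^{-1}L$ contains vectors $v_1,\dotsc,v_s$ of squared length at most $4n^{1+\eta}$ such that
\[
v_1,\gamma v_1,\dotsc,v_s,\gamma v_s
\]
are linearly independent.
\end{lem}

\begin{proof}
Take a maximal list $v_1,\dotsc,v_k$ with these properties, and suppose that $k<s$. Let $V_0$ be the span of the $v_i$ and the $\gamma v_i$. By maximality, every $y\in M\setminus V_0$ with $|y|^2\le4n^{1+\eta}$ satisfies
\[
\gamma y\in\Q y+V_0.
\]

By assumption, we can choose $y_1,\dotsc,y_l\in M$ that are independent modulo $V_0$, with $|y_i|^2\le n^{1+\eta}$ and $l\ge n-t-2k$. Then $\gamma y_i\equiv c_iy_i\pmod{V_0}$ for some $c_i\in\Q$. The same reasoning applies to the sums $y_i+y_{i'}$, and shows that all the $c_i$ have a common value $c$.

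Thus $\gamma-c$ maps a subspace of dimension $l$ into $V_0$, and
\[
\rank(\gamma-c)\le2k+(n-l)\le4s+t\le n/100.
\]
In particular, $c$ is a rational eigenvalue of an isometry of a definite space, so $c=\pm1$. This contradicts $r(\gamma)>n/100$.
\end{proof}

\begin{prop}\label{prop large}
The terms with $r(\gamma)>n/100$ contribute at most $n^{-\delta n^2}$ to the expectation in Theorem \ref{thm key}.
\end{prop}

\begin{proof}
The tuples $v$ and $v'=\gamma v$ from Lemma \ref{lem pairs} both lie in $L^s$ and have the same Gram matrix. By Lemma \ref{lem short} and Proposition \ref{prop coincidence}, the probability that the sum has any term with $r(\gamma)>n/100$ is therefore at most $2n^{-10\delta n^2}$.

For every $L$, Lemma \ref{lem crude} bounds the number of terms by $3^{n^2}Y^{2n+2}\le n^{3\delta n^2}$. Each term is at most $1$.
\end{proof}

\section{The Plancherel Measure in Large Rank}\label{sec limit}
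Put $\eps=1$ for $n$ odd and $\eps=-1$ for $n$ even. Let $\St$ be the standard representation of $U$, so that $P_k(u)=\tr u^k$. The adjoint representation is $\Sym^2\St$ if $\eps=1$ and $\wedge^2\St$ if $\eps=-1$. For $|z|<1$, we therefore have
\begin{equation}\label{eq density}
\det(1-z\Ad u)^{-1}=\sum_{d\ge0}z^d\tr\Sym^d(\Ad u)=\exp\sum_{k\ge1}\frac{z^k}{2k}\bigl(P_k^2+\eps P_{2k}\bigr).
\end{equation}

\subsection{Uniform Moment Bounds}
For a monomial $Q=P_{k_1}\cdots P_{k_l}$, put
\[
c_d(Q)=\int_UQ(u)\tr\Sym^d(\Ad u)\,du.
\]

\begin{lem}\label{lem invariants}
We have $|c_d(Q)|\le\exp(O_Q(1+\sqrt d))$, uniformly in $n$. Consequently, uniformly in $n$ and $p$,
\[
\int Q\,d\mu_p=\int_UQ\,du+O_Q(1/p).
\]
\end{lem}

\begin{proof}
Let $k=\sum k_i$. Then $Q(u)$ is the trace on $\St^{\otimes k}$ of $u$ composed with a permutation of the factors. Hence
\[
|c_d(Q)|\le\dim\bigl(\St^{\otimes k}\otimes\Sym^d\Ad\bigr)^U.
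\]
By the first fundamental theorem of invariant theory \cite{Wey39}, these invariants are spanned by complete contractions. In the orthogonal case, a contraction may also use one determinant tensor.

Up to sign, a contraction depends only on a graph with $k$ labeled leaves, $d$ unlabeled vertices of valence $2$, and at most one further vertex of valence $2m$. This graph is determined by:
\begin{itemize}
\item the length and endpoint of the path starting at each leaf,
\item the multiset of lengths of the cycles avoiding the last vertex,
\item the multiset of lengths of the loops at the last vertex.
\end{itemize}
The first datum takes $O_k((d+1)^k)$ values. The other two are partitions of integers at most $d$, and so take $\exp(O(\sqrt d))$ values. This proves the first claim.

By \eqref{eq plancherel} and \eqref{eq density},
\begin{equation}\label{eq quotient}
\int Q\,d\mu_p=\sum_{d\ge0}p^{-d}c_d(Q)\Big/\sum_{d\ge0}p^{-d}c_d(1).
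\end{equation}
The second claim follows, since $c_0(1)=1$ and $c_d(1)\ge0$.
\end{proof}

\subsection{The Gaussian Limit}
Let $X_1,X_2,\dotsc$ be independent real Gaussians. Give $X_k$ variance $k$, mean $0$ for odd $k$, and mean $-\eps$ for even $k$. The theorem of Diaconis--Shahshahani \cite{DS94} (see \cite{HR03} for the special orthogonal groups) states that the Haar integral over $U$ of a fixed polynomial in the $P_k$ equals the expectation of the same polynomial in the $X_k$, once $m$ is large.

\begin{prop}\label{prop limit}
Fix $p$ and the parity of $n$. As $n\to\infty$, the joint moments of the $P_k$ under $\mu_p$ converge to those of independent Gaussians with the means and variances of Theorem \ref{thm gaussian}.
\end{prop}

\begin{proof}
By Lemma \ref{lem invariants}, we may take the limit termwise in the two sums of \eqref{eq quotient}. Put $z=1/p$. By \eqref{eq density}, the numerator converges to the expectation of
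\[
Q(X)\exp\sum_{k\ge1}\frac{z^k}{2k}\bigl(X_k^2+\eps X_{2k}\bigr).
\]
To justify resumming the series, replace $\eps X_{2k}$ by $|X_{2k}|$ and $Q$ by $|Q|$. The expectation then factors over $k$. Each factor is finite because $z^k<1$, and for large $k$ it is $1+O(z^{k/2})$. So Fubini's theorem applies.

The exponential is a product of functions of the separate $X_k$, so the limiting variables remain independent. Put $e_k=1$ for even $k$ and $e_k=0$ for odd $k$. The $k$th variable has density proportional to
\[
\exp\left(-\frac{(1-z^k)y^2+2\eps e_k(1-z^{k/2})y}{2k}\right).
\]
Its variance is $k/(1-z^k)$, and its mean is $-\eps e_k/(1+z^{k/2})$.
\end{proof}

\section{Final Results}\label{sec final}

\subsection{Equidistribution}

\begin{proof}[Proof of Theorem \ref{thm main}]
In \eqref{eq trace}, the elements $\pm1$ contribute
\[
2\mass(\cG)(\dim\xi)f_\Phi(1).
\]
For the other elements, use $|\tr\xi(\gamma)|\le\dim\xi$, Lemma \ref{lem testfunction} and Theorem \ref{thm key}. We obtain
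\[
\sum_{\pi\in\cF}\Phi(\pi)=2\mass(\cG)\dim\xi\left(\int\Phi\prod_pd\mu_p+O\bigl(n^{-2n/5}\|\Phi\|\bigr)\right),
\]
with an absolute implied constant. For $\Phi=1$, this reads
\begin{equation}\label{eq dimension}
|\cF|=2\mass(\cG)\dim\xi\,\bigl(1+O(n^{-2n/5})\bigr).
\end{equation}
The theorem follows on taking the quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gaussian}]
A fixed monomial $\Phi$ in the $P_k(x_p)$ has bounded height and satisfies $\|\Phi\|\le n^{O(1)}$. Theorem \ref{thm main} and Proposition \ref{prop limit} therefore give the convergence of all joint moments. The variables are real by \S\ref{sec trace}, and a Gaussian law is determined by its moments.
\end{proof}

\subsection{Non-Tempered Forms}
Let $R_p(\pi)\ge1$ be the largest absolute value of the numbers $x_i^{\pm1}$ in $x_p(\pi)$.

\begin{thm}\label{thm density}
Fix $N$, a prime $p$, and $\theta_0>0$. Let $n$ be large in terms of these, and suppose that $p$ is good for $\cG$. Then for every $\xi$ and every $\theta\ge\theta_0$,
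\[
\#\{\pi\in\cF:R_p(\pi)\ge p^\theta\}\le n^{-\delta\theta n/2}\,|\cF|.
\]
\end{thm}

\begin{proof}
Let $h_l$ be the complete symmetric polynomial of degree $l$ in the $2m$ variables $x_i^{\pm1}$. Put
\[
k=\left\lfloor\frac{\delta n\log n}{2\log p}\right\rfloor,\qquad\Phi=\sum_{i=0}^{2m-1}h_{k-i}^2.
\]
For large $n$, we have $k>n$. The height of $\Phi$ is at most $Y$, and
\[
\|\Phi\|\le n\binom{k+n}{n}^2=n^{o(n)}.
\]
By Theorem \ref{thm main}, the nonnegative numbers $\Phi(\pi)$ have average at most $n^{o(n)}$.

Let $x$ be one of the $2m$ variables with $|x|=R=R_p(\pi)$, and let $e_i$ be the elementary symmetric polynomials in the other $2m-1$. Comparing generating series gives
\[
x^k=\sum_{i=0}^{2m-1}(-1)^ie_ih_{k-i}.
\]
Since $\sum|e_i|\le(2R)^n$, it follows that $\Phi(\pi)\ge4^{-n}R^{2k-2n}$. If $R\ge p^\theta$, this is at least $4^{-n}n^{3\delta\theta n/4}$. Markov's inequality finishes the proof.
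\end{proof}

\subsection{Low-Lying Zeros}\label{sec zeros}
We return to the setting of \S\ref{sec zerosintro}.

\subsubsection{Arthur Parameters}
We use the following consequence of \cite{Art13, Tai19}; see also \cite[Chs.~6, 8]{CL19}. For each $\pi\in\cF$, there are self-dual cuspidal representations $\pi_i$ of $\GL_{n_i}/\Q$ of level one and integers $d_i\ge1$, with $\sum n_id_i=2m$, that have two properties:
\begin{itemize}
\item The $2m$ Satake eigenvalues of $\pi$ at $p$ are the numbers $\alpha p^{(d_i-1)/2-l}$. Here $0\le l<d_i$, and $\alpha$ runs over the Satake eigenvalues of $\pi_i$.
\item If all $d_i=1$, then the product of the archimedean $L$-factors of the $\pi_i$ is $\prod_{l=1}^m\Gamma_\C(s+l-\frac12)$, and each $n_i$ is even.
\end{itemize}
Put $d(\pi)=\max_id_i$. The set $\cF_n^\gen$ consists of the forms with $d(\pi)=1$. For these, $\Lambda(s,\pi)=\prod_i\Lambda(s,\pi_i)$.

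The Satake eigenvalues of $\pi_i$ are stable under inversion, and have absolute value at most $p^{1/2}$ by \cite{JS81}. With $d=d(\pi)$, this gives
\begin{equation}\label{eq radius}
p^{(d-1)/2}\le R_p(\pi)\le p^{d/2}.
\end{equation}
By Theorem \ref{thm density} at $p=2$, for all $d\ge2$,
\begin{equation}\label{eq nongeneric}
\#\{\pi\in\cF:d(\pi)=d\}\le n^{-\delta(d-1)n/4}\,|\cF|.
\end{equation}

\subsubsection{The Explicit Formula}

\begin{proof}[Proof of Theorem \ref{thm zeros}]
The first claim follows by summing \eqref{eq nongeneric}. For the second, put $X=n^{\delta n/(8j)}$. For every $\pi\in\cF$, define
\[
\Sigma(\pi)=-\frac2\cL\sum_p\sum_{k\ge1}\frac{\log p}{p^{k/2}}\,\widehat\varphi\left(\frac{k\log p}\cL\right)P_k(x_p(\pi)).
\]
Only terms with $p^k\le X$ occur. For $\pi\in\cF_n^\gen$, the explicit formula \cite[Prop.~2.1]{RS96} gives
\[
Z(\pi,\varphi)=\frac2\cL\int_\R\varphi(y)\sum_{l=1}^m\operatorname{Re}\frac{\Gamma_\C'}{\Gamma_\C}\left(l+\frac{2\pi iy}\cL\right)dy+\Sigma(\pi).
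\]
By Stirling's formula, the first term is $\widehat\varphi(0)+O_\varphi(1/\log n)$. It remains to find the moments of $\Sigma$ of order $i\le j$ over $\cF_n^\gen$.

\smallskip
\noindent\underline{Adding the Non-Generic Forms:}
If $d(\pi)=d\ge2$, then \eqref{eq radius} gives $\Sigma(\pi)\ll_\varphi nX^{(d+1)/2}$. Hence
\[
\Sigma(\pi)^i\ll_{\varphi,j}n^j\,n^{3\delta(d-1)n/16}.
\]
By \eqref{eq nongeneric}, these forms contribute $o(1)$ to the average of $\Sigma^i$ over $\cF$. We may therefore average over all of $\cF$.

\smallskip
\noindent\underline{Passing to Plancherel Measure:}
Expand $\Sigma^i$ into products of $i$ power sums. Each product has height at most $X^j\le Y$ and norm at most $n^j$. The absolute values of the coefficients have sum $O_{\varphi,j}(X^j)$. By Theorem \ref{thm main}, the average of $\Sigma^i$ over $\cF$ differs from its integral against $\prod_{p\le X}\mu_p$ by
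\[
O_{\varphi,j}(n^jX^jn^{-n/3})=o(1).
\]

\smallskip
\noindent\underline{Computing the Limit:}
Under the product measure, different primes are independent. The symmetry $u\mapsto-u$ and Lemma \ref{lem invariants} give
\[
\int P_1\,d\mu_p=0,\qquad\int P_1^2\,d\mu_p=1+O(1/p),\qquad\int P_2\,d\mu_p=-1+O(1/p).
\]
Here we used that $\St$ is irreducible and symplectic. The same lemma bounds each moment of $P_1$ and $P_2$, uniformly in $n$ and $p$. We split $\Sigma$ according to $k$, and evaluate the sums over primes by Mertens' theorem and partial summation.
\begin{itemize}
\item The terms with $k\ge3$ have sum $O_\varphi(n/\cL)=o(1)$ everywhere on the compact torus.
\item The sum of the terms with $k=2$ has mean tending to $\int_0^\infty\widehat\varphi(u)\,du=\varphi(0)/2$. Its cumulant of each order $l\ge2$ is $O_{\varphi,l}(\cL^{-l})$.
\item The sum of the terms with $k=1$ has mean $0$. Its cumulant of each order $l\ge3$ is $O_{\varphi,l}(\cL^{-l})$, and its variance is
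\[
\frac4{\cL^2}\sum_p\frac{\log^2p}p\,\widehat\varphi\left(\frac{\log p}\cL\right)^2\bigl(1+O(1/p)\bigr)\longrightarrow2\int_\R|u|\widehat\varphi(u)^2\,du.
\]
\end{itemize}
So the first two parts converge to constants in every $L^q$ with $q<\infty$, and the third converges in moments to a centered Gaussian. Adding the archimedean term $\widehat\varphi(0)$ gives the stated mean and variance.
\end{proof}

\end{document}
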